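\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\one}{\mathbf1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\sB}{\mathsf B}
\newcommand{\sM}{\mathsf M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dsum}{\sideset{}{^*}\sum}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1.}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
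\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\esc}{esc}
\title[Self-avoiding walks in four dimensions]{Failure of mean-field growth for the self-avoiding walk in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\raggedbottom
\begin{abstract}
Let $c_n$ count the $n$-step nearest-neighbor self-avoiding walks from the origin of $\Z^4$, and let $\mu$ be the connective constant. We prove that $c_n\mu^{-n}$ is unbounded. Equivalently, the susceptibility is not bounded by any constant multiple of $(z_c-z)^{-1}$. The mean-field law proved by Hara and Slade for $d\ge5$ therefore fails for $d=4$. The proof uses no small parameter and assumes neither critical exponents nor a scaling limit.
\end{abstract}
\maketitle

\section{Introduction}
The number $c_n$ of $n$-step nearest-neighbor self-avoiding walks from the origin of $\Z^d$ is submultiplicative. Hence $\mu=\lim c_n^{1/n}$ exists and $c_n\ge\mu^n$ \cite{HM}. We ask whether this inequality can be reversed up to a constant:
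\begin{equation}\label{eq:MF}
 c_n\le K\mu^n\qquad(n\ge0).
\end{equation}
With $z_c=1/\mu$, this is equivalent to the mean-field bound $\chi(z)\le C(z_c-z)^{-1}$ for the susceptibility $\chi(z)=\sum_nc_nz^n$. For $d\ge2$ it is predicted to hold exactly when $d>4$. At the upper critical dimension $d=4$ the expected failure is only logarithmic, $c_n\sim A\mu^n(\log n)^{1/4}$; see \cite{MS} and \cite[Section 1.5]{BDGS}.

Above four dimensions, Hara and Slade \cite{HS} proved $c_n\sim A\mu^n$ by the lace expansion of Brydges and Spencer \cite{BS}. Duminil-Copin, Markar, Panis, and Slade \cite{DMPS} recently gave a random walk approach to high-dimensional models. In any dimension, a differential inequality of Bovier, Felder, and Fr\"ohlich \cite{BFF} shows that \eqref{eq:MF} follows from finiteness of the bubble diagram, the squared $\ell^2$ norm of the critical two-point function. That inequality gives no information when the diagram diverges.

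In four dimensions, the known results on the critical behavior require a weak interaction. Brydges, Evans, and Imbrie \cite{BEI} treated a hierarchical lattice. Bauerschmidt, Brydges, and Slade \cite{BBS} obtained the logarithmic correction, with exponent $1/4$, for the susceptibility of the continuous-time weakly self-avoiding walk on $\Z^4$ at small coupling. Results without a small parameter exist for the Ising model, where reflection positivity is available: Aizenman and Duminil-Copin \cite{ADC} proved Gaussianity of the scaling limits, and Duminil-Copin and Panis \cite{DP} proved divergence of the bubble diagram.

For the standard walk in low dimensions, the upper bounds on $c_n$ go back to Hammersley and Welsh \cite{HW} and Kesten \cite{K2}; see \cite{Hut,APPP,Lu} for later work. To our knowledge, no lower bound on $\Z^4$ has exceeded a constant multiple of $\mu^n$, even along a subsequence. We prove that \eqref{eq:MF} fails there.

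\begin{maintheorem}\label{thm:main}
For the nearest-neighbor self-avoiding walk on $\Z^4$,
\begin{equation}\label{eq:main}
 \sup_{n\ge0}\frac{c_n}{\mu^n}=\infty,\qquad
 \limsup_{z\uparrow z_c}\,(z_c-z)\chi(z)=\infty,\qquad
 \liminf_{n\to\infty}\frac{c_{2n}}{c_n^2}=0.
\end{equation}
\end{maintheorem}

The last ratio is the probability that two independent uniform $n$-step self-avoiding walks from the origin meet only there. Together with \cite{HS}, the theorem shows that for $d\ge4$ the bound \eqref{eq:MF} holds if and only if $d\ge5$. The result is qualitative. We do not obtain the rate $(\log n)^{1/4}$, nor divergence along the full sequence, and we do not treat $d=2,3$.

The proof assumes \eqref{eq:MF} and derives incompatible upper and lower bounds for the bubble diagram. The upper bound is the main part. The assumption produces a stationary two-sided self-avoiding walk whose past and future avoid each other with positive probability even when sampled independently. We adapt the second-moment argument of Lyons, Peres, and Schramm \cite{LPS} for intersections of Markov chains to conclude that typical walks have a square-summable Green function. That argument needs the past and the future to have comparable Green functions, and an ergodic component of our walk need not be symmetric. We recover enough symmetry from the map $k\mapsto2k$ in Fourier space; this step uses $d\ge4$. A stopping argument then passes from typical walks to all walks.

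For the lower bound we compare finite-memory approximations at successive dyadic scales. The change in their diffusion constants is controlled by the increment of the truncated bubble diagram, and these increments telescope. The walk is therefore at most diffusive. Since $d\le4$, every dyadic scale then contributes a fixed positive amount to the diagram.

\section{Conventions and the stationary walk}\label{sec:setup}
From now on $d=4$. A \emph{word} is a finite sequence $w=w_1\cdots w_n$ of vectors $\pm e_i$. Write $|w|=n$, $S_t(w)=w_1+\dots+w_t$, $S(w)=S_n(w)$, and $\bar w=(-w_n)\cdots(-w_1)$. Let $\cL_n$ be the set of words of length $n$ for which $S_0,\dots,S_n$ are distinct, and put $\cL=\bigcup_{n\ge0}\cL_n$. For $W\subset\cL$ define its weight and Green function by
\[
 \wt(W)=\sum_{w\in W}\mu^{-|w|},\qquad G_W(x)=\wt\{w\in W:S(w)=x\}.
\]
We call $W$ \emph{thin} if $G_W\in\ell^2(\Z^4)$. Let $G_{W,n}$ be the contribution to $G_W$ of the lengths $n\le|w|<2n$. Abbreviate $G=G_{\cL}$, $G_n=G_{\cL,n}$, and $g_t=G_{\cL_t}$. The bubble diagram is $\sB=\norm G_2^2$. A starred sum runs over powers of two.

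\begin{lemma}\label{lem:tauber}
If $x_n\ge0$, $x_{m+n}\le x_mx_n$, and $\sum_nx_nz^n\le C/(1-z)$ for $0<z<1$, then $x_n\le(eC)^2$ for $n\ge1$.
\end{lemma}
\begin{proof}
The choice $z=n/(n+1)$ gives $\sum_{s\le n}x_s\le eC(n+1)$. Thus $x_s+x_{n-s}\le2eC$ for some $s$, and $x_n\le x_sx_{n-s}\le(eC)^2$.
\end{proof}

\emph{Until Section~\ref{sec:end} we assume \eqref{eq:MF}.} Then $1\le\wt(\cL_n)\le K$ and $\norm{G_{W,n}}_1\le Kn$. Expanding the square gives
\begin{equation}\label{eq:sup-to-l2}
 \Bigl\lVert\dsum_{n\le N}G_{W,n}\Bigr\rVert_2^2\le4K\dsum_{n\le N}n\norm{G_{W,n}}_\infty.
\end{equation}

Give infinite words the distance $\mu^{-m}$, where $m$ is the length of their longest common prefix. Let $\Omega$ be the compact set of infinite self-avoiding words, and let $T$ delete the first letter. Write $[w]$ for the set of words beginning with $w$. Let $P$ be one-dimensional Hausdorff measure restricted to $\Omega$. Covering by cylinders gives $P(\Omega)\le K$. Prefixing by $w$ is a similarity of ratio $\mu^{-|w|}$, so for Borel $A\subset\Omega$,
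\begin{equation}\label{eq:conformal}
 P(wA)=\mu^{-|w|}P\{\omega\in A:w\omega\in\Omega\}.
\end{equation}
A measure giving each $[w]$ mass at most $\mu^{-|w|}$ is dominated by Hausdorff measure. Applying this in each variable to a measure $\Theta$ on $\Omega^2$ shows that
\begin{equation}\label{eq:domination}
 \Theta([u]\times[v])\le C\mu^{-|u|-|v|}\ \text{ for all }u,v
 \quad\Longrightarrow\quad\Theta\le C\,P\otimes P.
\end{equation}

For a two-sided sequence of steps $\xi=(\xi_t)_{t\in\Z}$, set $S_0=0$ and $S_t-S_{t-1}=\xi_t$. Its future is $\xi^+=\xi_1\xi_2\cdots$ and its past is $\xi^-=(-\xi_0)(-\xi_{-1})\cdots$. Let $X$ be the set of $\xi$ for which all $S_t$ are distinct, identified with a subset of $\Omega^2$ by $\xi\mapsto(\xi^-,\xi^+)$. On $X$ we write $T$ for the left shift and $[w]$ for the event $\xi^+\in[w]$. Define
\[
 \sM=(P\otimes P)|_X.
\]
Let $\cC$ be the $\sigma$-field of events that agree, up to $\sM$-null sets, both with an event of the past and with an event of the future. Fix also a subsequential limit $\nu_0$ of the uniform measures on $\cL_{2n}$ seen from the midpoint. It is a probability measure on $X$.

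\begin{lemma}\label{lem:stationary}
The measure $\sM$ is $T$-invariant, and $\nu_0\le K^2\sM$. The $\sigma$-field $\cC$ is purely atomic and contains the invariant events.
\end{lemma}
\begin{proof}
By \eqref{eq:conformal}, the sequences $\bar\alpha a\omega\in X$, with $a$ a letter, carry the measure $\mu^{-1}P(d\alpha)P(d\omega)$ whether the origin is placed before or after $a$. This is invariance. The bound on $\nu_0$ follows from \eqref{eq:domination}, because $c_{n-|u|}c_{n-|v|}/c_{2n}\le K^2\mu^{-|u|-|v|}$.

Suppose $D\in\cC$ splits into $j$ sets of $\cC$ of equal measure. Up to null sets they lie in rectangles $A_i\times B_i$, with the $A_i$ disjoint and the $B_i$ disjoint. Hence
\[
 \sqrt{j\,\sM(D)}\le\sum_i\sqrt{P(A_i)P(B_i)}\le K,
\]
and $\cC$ has no nonatomic part. Finally, the projection of a cylinder function onto invariant functions is the limit of both its forward and its backward ergodic averages, so it is $\cC$-measurable.
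\end{proof}

Thus $\sM\ne0$, and up to a null set $X$ is a countable union of invariant sets of positive measure on which $T$ is ergodic. We call them \emph{components}. We will use the fact that a measure absolutely continuous with respect to $P\otimes P$ is absolutely continuous with respect to the product of its own marginals.

\section{The Green function of typical walks}\label{sec:typical}
Our first goal is square summability for the words seen from a set of positive measure in each component.

\begin{proposition}\label{prop:typical}
Every component $Y$ contains a set $E$ of positive measure such that $\{w:\sM(E\cap[w])>0\}$ is thin.
\end{proposition}

Fix $Y$, put $\nu=\sM(\,\cdot\mid Y)$, and choose an atom $D\subset Y$ of $\cC$. Constants in this section may depend on these choices. By \eqref{eq:conformal},
\begin{equation}\label{eq:gibbs-upper}
 \nu[w]\le C\mu^{-|w|}.
\end{equation}
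Let $\Lambda\subset\Z^4$ be the group generated by the $x$ such that $\nu(D\cap T^{-t}D\cap\{S_t=x\})>0$ for some $t\ge0$. Its rank $r$ is positive, since the walk is self-avoiding and returns to $D$. Let $\Gamma\subset\T^4$ be its annihilator. Then $\T^4/\Gamma$ is a torus of dimension $r$. We use normalized Haar measure and write $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$.

\subsection{The characteristic exponent}
For measurable $A,B\subset Y$, define
\begin{align*}
 p_n^{A,B}(x)&=\frac1n\sum_{n\le t<2n}\nu\bigl(A\cap T^{-t}B\cap\{S_t=x\}\bigr),\\
 q_n^{A,B}(x)&=\frac1{n^2}\sum_{n\le s,t<2n}\nu\bigl(A\cap T^{-s-t}B\cap\{S_{s+t}=x\}\bigr).
\end{align*}
Put $\Phi(\zeta)=\int_1^2e^{-\tau\zeta}\,d\tau$. The next lemma says that these kernels have the Fourier asymptotics of a process with independent increments.

\begin{lemma}\label{lem:psi}
There is a bounded measurable $\Gamma$-periodic function $\psi$ on $\T^4$, with $\re\psi\ge0$, such that $\psi(k_i)\to0$ if and only if $\dist(k_i,\Gamma)\to0$, and the following hold.
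\begin{enumerate}
\item[(a)] For $A,B\subset D$, uniformly in $k$ as $n\to\infty$,
\[
 \hat p_n^{A,B}=\nu(A)\nu(B)\Phi(n\psi)+o(1),\qquad
 \hat q_n^{A,B}=\nu(A)\nu(B)\Phi(n\psi)^2+o(1).
\]
\item[(b)] For $A,B\subset Y$, we have $\hat p_{n_i}^{A,B}(k_i)\to0$ whenever $n_i|\psi(k_i)|\to\infty$.
\item[(c)] As $\dist(k,\Gamma)\to0$, we have $|\psi(2k)|\le(2+o(1))\bigl(|\psi(k)|+\re\psi(k)\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define unitary operators on $L^2(\nu)$ by $U_kf=e^{ik\cdot\xi_1}f\circ T$, so that $U_k^tf=e^{ik\cdot S_t}f\circ T^t$. Forward and backward averages show, as in Lemma~\ref{lem:stationary}, that every $U_k$-invariant function is $\cC$-measurable. Such a function is constant on $D$, and its modulus is constant on $Y$. It follows that $U_k$ has no nonzero invariant function unless $k\in\Gamma$.

\step{Limits of resolvents}
For real $n\ge0$ let $R_{n,k}=(1+n(1-U_k))^{-1}$. This is the average of $U_k^\tau$ over a geometric time $\tau\ge0$ of mean $n$, so it is a contraction. Also $\norm{(1-U_k)R_{n,k}}\le2/n$, $\norm{n\,\partial_nR_{n,k}}\le2$, and
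\begin{equation}\label{eq:resolvent}
 (n-n')R_{n',k}R_{n,k}=nR_{n,k}-n'R_{n',k}.
\end{equation}
Suppose $n_i\to\infty$ and $k_i\to\gamma$. Along a subsequence, $R_{\lambda n_i,k_i}$ converges in the weak operator topology, locally uniformly in $\lambda>0$. The limit satisfies $U_\gamma R(\lambda)=R(\lambda)U_\gamma=R(\lambda)$. In particular it vanishes if $\gamma\notin\Gamma$.

If $\gamma=0$, ergodicity shows that $R(\lambda)$ is a scalar $\phi(\lambda)$ times the projection onto constants. The functions $R_{\lambda n_i,k_i}\one$ and $R_{\lambda'n_i,k_i}^*\one$ are bounded by one and converge weakly to constants. The first depends on the future and the second on the past. Since $\nu$ has an integrable density with respect to the product of its marginals, their inner product tends to $\phi(\lambda)\phi(\lambda')$. Thus \eqref{eq:resolvent} gives
\[
 (\lambda-\lambda')\phi(\lambda)\phi(\lambda')=\lambda\phi(\lambda)-\lambda'\phi(\lambda').
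\]
Either $\phi\equiv0$, or $(1/\phi(\lambda)-1)/\lambda$ is a constant $\zeta$. In the latter case $\re\zeta\ge0$ because $|\phi|\le1$; in the former put $\zeta=\infty$.

Matrix elements between functions supported in $D$ are $\Gamma$-periodic in $k$. Hence for every $\gamma$ there is, along a subsequence, a number $\zeta\in\{\re\zeta\ge0\}\cup\{\infty\}$ with
\begin{equation}\label{eq:zeta}
 \ip{R_{\lambda n_i,k_i}\one_B}{\one_A}\longrightarrow\frac{\nu(A)\nu(B)}{1+\lambda\zeta}
 \qquad(A,B\subset D,\ \lambda>0).
\end{equation}
It is finite only if $\gamma\in\Gamma$. If $\zeta=\infty$, then $R(\lambda)=0$, because the spaces $U_\gamma^tL^2(D)$ span $L^2(\nu)$.

\step{Definition of the exponent}
Put $\rho_n(k)=\nu(D)^{-2}\ip{R_{n,k}\one_D}{\one_D}$. This function is jointly continuous and $\rho_0\ge1$. The spectral theorem gives $\re\rho_n(0)\ge1$, and $\rho_n(k)\to0$ as $n\to\infty$ for $k\notin\Gamma$. For such $k$, let $m(k)$ be the least $n$ with $|\rho_n(k)|=1/2$. It is bounded below and tends to infinity as $\dist(k,\Gamma)\to0$. Define $\psi_0$ and $\psi$ by
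\[
 \rho_{m(k)}(k)=\frac1{1+m(k)\psi_0(k)},\qquad\psi=|\re\psi_0|+i\im\psi_0.
\]
Then $1\le m|\psi|\le3$. On $\Gamma$ set $m=\infty$ and $\psi=0$.

We claim that $\zeta=\lim n_i\psi(k_i)$ in \eqref{eq:zeta}. We may assume that $m(k_i)/n_i$ converges in $[0,\infty]$. If the limit is positive and finite, the claim follows from local uniformity in $\lambda$. If it is infinite, then $|1+\lambda\zeta|\le2$ for all $\lambda$, so $\zeta=0$.

If the limit is zero, we must show that $\zeta=\infty$. For $\re z\ge0$, the inequality $|1+z|\ge2$ implies $|1+2z|>2$. By \eqref{eq:zeta} and compactness there is therefore an $n_0$ such that, for $n\ge n_0$ and all $k$, $|\rho_n(k)|\le1/2$ implies $|\rho_{2n}(k)|\le1/2$. Were $\zeta$ finite, we would have $\gamma\in\Gamma$ and $m(k_i)\to\infty$. Then $|\rho_{2^jm(k_i)}(k_i)|\le1/2$ for all $j\ge0$ and large $i$, giving $|1+\lambda\zeta|\ge2$ for arbitrarily small $\lambda$. This is impossible, and the claim follows. The choice $n_i=m(k_i)$ also shows that $\psi(k_i)\to0$ forces $\dist(k_i,\Gamma)\to0$.

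\step{Proof of (a) and (b)}
The functions $\tau\mapsto\ip{U_{k_i}^{\lfloor\tau n_i\rfloor}\one_B}{\one_A}$ are bounded by one, and \eqref{eq:zeta} identifies the limit of their Laplace transforms. For $A,B\subset D$ and finite $\zeta$ they therefore converge weak-$*$ in $L^\infty(0,\infty)$ to $\nu(A)\nu(B)e^{-\tau\zeta}$. For $\zeta=\infty$ they converge weak-$*$ to zero for all $A,B\subset Y$. Test against $\one_{[1,2]}$ and $\one_{[1,2]}*\one_{[1,2]}$. Since every sequence has a subsequence of this kind, (a) and (b) follow.

\step{Proof of (c)}
If $|Z|=1$, then $1-Z^2=2(1-Z)-(1-Z)^2$ and $|1-Z|^2=2\re(1-Z)$. Hence
\[
 |1-\E Z^2|\le2|1-\E Z|+2\re(1-\E Z).
\]
Let $k_i\to0$ with $k_i\notin\Gamma$, and put $n_i=1/|\psi(k_i)|$. Take $Z=e^{ik_i\cdot S_\tau}$, with $\tau$ an independent geometric time of mean $\lambda n_i$. Along a subsequence, $\E Z\to(1+\lambda\zeta)^{-1}$ and $\E Z^2\to(1+\lambda\zeta')^{-1}$, where $|\zeta|=1$ and $\zeta'=\lim n_i\psi(2k_i)$. Dividing by $\lambda$ and letting $\lambda\downarrow0$ gives $|\zeta'|\le2|\zeta|+2\re\zeta$. Periodicity now gives (c).
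\end{proof}

\subsection{Symmetry from frequency doubling}
For $N\ge1$ and $\eps>0$, set
\[
 V(N)=\int\min\bigl(N,|\psi|^{-1}\bigr)^2\,dk,\qquad
 V_\eps(N)=\int_{\{|\psi|\ge2/N,\ |\arg\psi|\ge\eps\}}|\psi|^{-2}\,dk.
\]
The function $V$ is positive and nondecreasing, and $V(2N)\le4V(N)$. Summing a geometric series gives
\begin{equation}\label{eq:low-volume}
 \dsum_{n\le N}n^2\,\bigl|\{k:n|\psi(k)|\le M\}\bigr|\le2M^2V(N)\qquad(M\ge1).
\end{equation}
We will show that a divergence of $V$ must come from frequencies at which $\psi$ is nearly real. When $r<4$ this needs a displacement bound. Its proof uses the unfolding of Hammersley and Welsh \cite{HW} and Kesten's factorization at cut times \cite{K1}.

\begin{lemma}\label{lem:flat}
If $r<4$, then $\int|S_n|\,d\nu\le n^{1/2+o(1)}$.
\end{lemma}
\begin{proof}
Choose a nonzero linear form $\ell$ vanishing on $\Lambda$. The heights of $w\in\cL$ are $y_t=\ell(S_t(w))$. Call $t\in[0,|w|]$ a cut time if $y_s\le y_t$ for $s\le t$ and $y_s>y_t$ for $s>t$. Let $\mathcal H_+$ consist of the words for which $0$ is a cut time, and $\mathcal H_-$ of those for which $|w|$ is a cut time. Let $\mathcal I_\pm\subset\mathcal H_\pm$ consist of the words with exactly one cut time. The elements of $\mathcal H_0=\mathcal H_+\cap\mathcal H_-$ are called bridges. Write $H_\pm,I_\pm,H_0$ for the generating functions by length, at $z<z_c$.

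If $u\in\mathcal H_-$ and $v\in\mathcal H_+$, then $uv\in\cL$, and its cut times are those of its two factors. Splitting at the first and last cut times gives
\begin{equation}\label{eq:cuts}
 H_\pm=I_\pm H_0,\qquad I_-H_0I_+\le\chi.
\end{equation}
The bridges with a given final height have generating function at most one. At height zero there is only the empty word. At a positive height, all concatenations of such bridges are distinct self-avoiding words, and $\chi(z)<\infty$.

Fix $\eta>0$ and put $z_n=z_ce^{-1/n}$. Let $W$ be the set of self-avoiding words of length at most $n$ that end at height zero and have no run of more than $\eta n$ nonzero heights. For almost every $\xi\in D$, the height vanishes at every return to $D$. The ergodic theorem and \eqref{eq:gibbs-upper} give $\wt(W)\ge cn$ for large $n$, with $c$ independent of $\eta$.

Split $w\in W$ as $w'w''$ at the last time of maximal height. Then $w'\in\mathcal H_-$, and negating the letters of $w''$ gives a word $-w''\in\mathcal H_+$. Write
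\[
 w'=ub,\qquad -w''=b'v,\qquad u\in\mathcal I_-,\quad v\in\mathcal I_+,\quad b,b'\in\mathcal H_0.
\]
The heights of $w$ are positive after each step of $b$, so $|b|\le\eta n$. Since $w$ ends at height zero, $u,b,v$ determine the final height of $b'$. Consequently
\[
 cn\le\wt(W)\le e^2I_-(z_n)I_+(z_n)H_0(z_{\eta n}).
\]
As $\chi(z_n)\le2Kn$, \eqref{eq:cuts} yields $H_0(z_n)\le CH_0(z_{\eta n})$ for large $n$, with $C$ independent of $\eta$. Thus $H_0(z_n)=n^{o(1)}$, and $H_-(z_n)H_+(z_n)\le n^{1+o(1)}$.

A prefix ending at a strict record of the height belongs to $\mathcal H_-$, and reversing the order of its letters gives a word of $\mathcal H_+$. The mean number of records of a uniform word in $\cL_n$ is therefore at most $eK\min(H_-(z_n),H_+(z_n))\le n^{1/2+o(1)}$. This bounds the mean positive part of $\ell(S_n)$ up to a constant. Lattice symmetries give the same bound for $|S_n|$, and \eqref{eq:gibbs-upper} transfers it to $\nu$.
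\end{proof}

\begin{lemma}\label{lem:angle}
If $V(N)\to\infty$, there is a sequence of powers of two $N\to\infty$ along which $V_\eps(N)=o(V(N))$ for every $\eps>0$.
\end{lemma}
\begin{proof}
We first show that, along powers of four,
\begin{equation}\label{eq:ratio}
 \liminf_{N\to\infty}\frac{16V(N/4)}{V(N)}\le2^r.
\end{equation}
For $r=4$ this is monotonicity. Let $r<4$ and $\delta>0$. Lemma~\ref{lem:flat} gives $\hat p_N^{D,D}(k)-\hat p_N^{D,D}(0)\to0$ uniformly for $|k|\le N^{-1/2-\delta}$. By Lemma~\ref{lem:psi}(a), $\Phi(N\psi)\to1$ and hence $N\psi\to0$ on that ball. Periodicity gives $V(N)\ge cN^{2-r/2-r\delta}$ for large $N$. Failure of \eqref{eq:ratio} would give $V(N)\le CN^{2-r/2-c}$ for some $c>0$, which is impossible for small $\delta$.

Work on $\T^4/\Gamma$, and put $\kappa=2/(1+\cos\arg\psi)\in[1,2]$. Given $\eta>0$, choose a neighborhood $O$ of zero on which doubling is injective and, by Lemma~\ref{lem:psi}(c),
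\[
 \frac4{|\psi(2k)|}\ge(1-\eta)\frac{\kappa(k)}{|\psi(k)|}.
\]
Doubling multiplies the measure of subsets of $O$ by $2^r$, and $1/|\psi|$ is bounded off $O$. Therefore
\begin{align*}
 16V(N/4)=\int\min\bigl(N,4/|\psi|\bigr)^2
 &\ge2^r(1-\eta)^2\int_O\min\bigl(N,\kappa/|\psi|\bigr)^2\\
 &\ge2^r(1-\eta)^2\bigl(V(N)+c_\eps V_\eps(N)-C_\eta\bigr).
\end{align*}
Divide by $V(N)$, follow a sequence realizing \eqref{eq:ratio}, and let $\eta\downarrow0$.
\end{proof}

\subsection{Good times and high frequencies}
The errors in Lemma~\ref{lem:psi} have no rate, so they cannot simply be integrated over the torus. The next two lemmas control the high frequencies by comparing the walk with itself at neighboring scales.

\begin{lemma}\label{lem:good}
There is a set $E\subset D$ with $\nu(E)>0$ such that $W=\{w:\nu(E\cap[w])>0\}$ satisfies
\begin{equation}\label{eq:sup-bound}
 \dsum_{n\le N}n\norm{G_{W,n}}_\infty\le CV(N)\qquad(N\ge1).
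\end{equation}
\end{lemma}
\begin{proof}
\step{A lower bound for cylinders}
Put $h^+(\xi)=P\{\omega:(\xi^-,\omega)\in Y\}$ and $h^-(\xi)=P\{\alpha:(\alpha,\xi^+)\in Y\}$. Both are positive $\nu$-almost everywhere. For $w\in\cL_t$ let $Y_w=\{(\alpha,\omega):\bar\alpha w\omega\in Y\}$. By \eqref{eq:conformal} and Fubini, for almost every $\xi\in[w]$,
\[
 \sM(Y)\mu^t\int_{[w]}\frac{d\nu}{h^+\circ T^t}
 =P\bigl\{\alpha:P\{\omega:(\alpha,\omega)\in Y_w\}>0\bigr\}\ge h^-(\xi).
\]
The case $t=0$ shows that $1/h^+$ is integrable. By martingale convergence,
\[
 h^*=\sup_{t\ge0}\E_\nu\bigl[1/h^+\mid\xi_{1-t},\dots,\xi_0\bigr]
\]
is finite almost everywhere. The integral above is at most $\nu[w]\,h^*(T^t\xi)$. Choose $\delta>0$ so that $E_0=D\cap\{h^-\ge\delta,\ h^*\le1/\delta\}$ has positive measure. Almost surely,
\begin{equation}\label{eq:gibbs-lower}
 \nu[\xi_{s+1}\cdots\xi_t]\ge c\mu^{-(t-s)}\qquad\text{whenever }s\le t\text{ and }T^s\xi,T^t\xi\in E_0.
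\end{equation}

\step{The square norm}
The ergodic theorem gives sets $E_2\subset E_1\subset E_0$ of positive measure and an $n_0$ with the following property. For $i=1,2$, $\xi\in E_i$, and $n\ge n_0$, at least $cn$ times $t\in[n,2n)$ satisfy $T^t\xi\in E_{i-1}$. Put
\[
 W'=\{w:\nu(E_1\cap[w]\cap T^{-|w|}E_0)>0\},\qquad b_n=\norm{G_{W',n}}_2^2.
\]
Let $n\ge n_0$. By \eqref{eq:gibbs-lower}, a word of $W'$ with length in $[4n,8n)$ has at least $cn$ factorizations $uv$ with $u\in W'$, $n\le|u|<2n$, and $\mu^{-|v|}\le C\nu[v]$. Hence
\[
 G_{W',4n}\le C\,G_{W',n}*\bigl(p_{2n}^{Y,Y}+p_{4n}^{Y,Y}\bigr).
\]
Apply Parseval's identity and Lemma~\ref{lem:psi}(b). For a sufficiently large fixed $M$,
\[
 b_{4n}\le Cn^2\,|\{n|\psi|\le M\}|+\tfrac14b_n.
\]
Summation and \eqref{eq:low-volume} give $\sum^*_{n\le N}b_n\le CV(N)$.

\step{The supremum norm}
Take $E=E_2$. Cut a word of $W$ with length in $[8n,16n)$ at two visits to $E_1$, one in $[n,2n)$ and one in $[4n,8n)$. There are at least $cn^2$ choices. The first two factors lie in $W'$, and the possible third factors have total weight at most $12Kn$. Thus
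\[
 n\norm{G_{W,8n}}_\infty\le C\norm{G_{W',n}*(G_{W',2n}+G_{W',4n})}_\infty\le C(b_n+b_{2n}+b_{4n}).
\]
This proves \eqref{eq:sup-bound}.
\end{proof}

Keep these sets $E$ and $W$. For $A\subset E$ and $B\subset Y$, \eqref{eq:gibbs-upper} gives
\begin{equation}\label{eq:pq}
 p_n^{A,B}\le Cn^{-1}G_{W,n},\qquad q_n^{A,B}\le Cn^{-1}G_{W,2n}.
\end{equation}

\begin{lemma}\label{lem:high}
If $V(N)\to\infty$, then for all $A,B\subset E$,
\[
 \lim_{M\to\infty}\limsup_{N\to\infty}\frac1{V(N)}\dsum_{n\le N}n^2\int_{\{n|\psi|>M\}}|\hat q_n^{A,B}|^2\,dk=0.
\]
\end{lemma}
\begin{proof}
Fix $\eta>0$ and write $q_n=q_n^{A,B}$. Approximate the density of $\nu$ with respect to the product of its marginals, within $\eta$ in $L^1$, by a finite sum $\sum_j\alpha_j\one_{A_j}\otimes\one_{B_j}$. Here $A_j$ is an event of the past and $B_j$ an event of the future. We claim that
\begin{equation}\label{eq:decouple}
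 q_n=\sum_j\alpha_j\,p_n^{A,A_j}*p_n^{B_j,B}+e_n,\qquad\limsup_n\norm{e_n}_1\le\eta.
\end{equation}
Indeed, $q_n(x)$ is the average of $\nu(T^sA\cap T^{-t}B\cap\{S_t-S_{-s}=x\})$ over $s,t\in[n,2n)$. For cylinder sets $A,B$ and large $n$, the event $T^sA$ depends on the past and $T^{-t}B$ on the future, which gives \eqref{eq:decouple}. Approximation in measure, with the $\alpha_j,A_j,B_j$ fixed, extends it to all measurable sets.

Let $\sigma_n$ be $p_n^{D,D}$ normalized to a probability, so that $\hat\sigma_n=\Phi(n\psi)+o(1)$ uniformly. For a power of two $L$ and large dyadic $n$, put
\[
 f_n=q_n-q_n*\sigma_{n/L},\qquad
 \delta_{n,L}=\max_j\sup_k\bigl|(1-\hat\sigma_{n/L})\,\hat p_n^{B_j,B}\bigr|.
\]
Use Lemma~\ref{lem:psi}(a) where $n|\psi|\le\sqrt L$ and Lemma~\ref{lem:psi}(b) elsewhere. This gives $\limsup_n\delta_{n,L}\to0$ as $L\to\infty$. Since $\norm{f_n}_\infty\le\norm{q_n}_\infty$, inserting \eqref{eq:decouple} in one factor of $\ip{f_n}{f_n}$ yields
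\[
 \norm{f_n}_2^2\le2\norm{q_n}_\infty\norm{e_n}_1+\delta_{n,L}\norm{f_n}_2\sum_j|\alpha_j|\,\norm{p_n^{A,A_j}}_\infty^{1/2}.
\]
For $L$ sufficiently large, \eqref{eq:pq} and \eqref{eq:sup-bound} now give
\[
 \dsum_{n\le N}n^2\norm{f_n}_2^2\le C\eta V(N)+O(1),
\]
with $C$ independent of $\eta$. Finally $|\Phi(\zeta)|\le2/|\zeta|$. On $\{n|\psi|>8L\}$ we therefore have $|\hat\sigma_{n/L}|\le1/2$ and $|\hat q_n|\le2|\hat f_n|$ for large $n$. Let $\eta\downarrow0$.
\end{proof}

\subsection{Intersections of the past and the future}
We can now apply the second-moment method.

\begin{proof}[Proof of Proposition~\ref{prop:typical}]
By \eqref{eq:sup-to-l2} and Lemma~\ref{lem:good}, it suffices to show that $V$ is bounded. Suppose not, and let $N\to\infty$ along the sequence of Lemma~\ref{lem:angle}. For $(\xi,\xi')\in E\times E$, let $I_n$ count the quadruples $s,s',t,t'\in[n,2n)$ such that
\[
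 T^{-s-s'}\xi\in E,\qquad T^{t+t'}\xi'\in E,\qquad S_{-s-s'}(\xi)=S_{t+t'}(\xi').
\]
Put $J_N=\sum^*_{n\le N/64}n^{-2}I_n$.

\step{First moment}
For $A,A'\subset E$, stationarity and Fourier inversion give
\[
 \int_{A\times A'}J_N\,d\nu\,d\nu=\dsum_{n\le N/64}n^2\int\hat q_n^{E,A}\,\hat q_n^{A',E}\,dk.
\]
By Lemma~\ref{lem:high}, the contribution of $n|\psi|>M$ is an arbitrarily small multiple of $V(N)$ when $M$ and then $N$ are large. By Lemma~\ref{lem:psi}(a) and \eqref{eq:low-volume}, the real part of the remaining contribution is
\begin{equation}\label{eq:first}
 \nu(E)^2\nu(A)\nu(A')\dsum_{n\le N/64}n^2\int_{\{n|\psi|\le M\}}\re\bigl(\Phi(n\psi)^4\bigr)\,dk+o(V(N)).
\end{equation}
Split the integrals into three regions.

Where $n|\psi|\le1/32$, the integrand is at least $3/4$. If $|\psi(k)|\le1/32$, the largest $n$ placing $k$ in this region is at least $\min(N,1/|\psi(k)|)/64$. This region thus contributes at least $\frac34\,64^{-2}(V(N)-32^2)$ to the sum.

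Since $\Phi$ is positive on $[0,M]$, there is an $\eps>0$ such that the integrand is nonnegative where $|\arg\psi|<\eps$. In the remaining region, $|\psi|>2/N$ and $|\arg\psi|\ge\eps$. Its contribution has absolute value at most $2M^2V_\eps(N)=o(V(N))$.

Letting $M\to\infty$, we obtain a constant $c>0$, independent of $A,A'$, with
\begin{equation}\label{eq:rectangles}
 \liminf_N\frac1{V(N)}\int_{A\times A'}J_N\,d\nu\,d\nu\ge c\,\nu(A)\nu(A').
\end{equation}

\step{Second moment}
Put $\mathcal R_\pm(\xi)=\{S_{\pm t}(\xi):1\le t<N,\ T^{\pm t}\xi\in E\}$. Then $J_N\le|\mathcal R_-(\xi)\cap\mathcal R_+(\xi')|$. Let $F$ be the Green function of the words of $W$ with length less than $N$. Almost surely, every word starting at a visit to $E$ lies in $W$. By \eqref{eq:gibbs-upper},
\[
 \nu(E\cap\{x,y\in\mathcal R_+\})\le C\bigl(F(x)F(y-x)+F(y)F(x-y)\bigr).
\]
The same holds for $\mathcal R_-$ with $F$ replaced by $F(-\,\cdot)$. Cauchy--Schwarz in $(x,y)$, followed by \eqref{eq:sup-to-l2} and \eqref{eq:sup-bound}, gives
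\[
 \int_{E\times E}J_N^2\,d\nu\,d\nu\le C\norm F_2^4\le CV(N)^2.
\]

\step{Contradiction}
The functions $J_N/V(N)$ have a weak limit point in $L^2(E\times E)$. By \eqref{eq:rectangles}, it is at least $c$ almost everywhere. However, every $J_N$ vanishes on
\[
 \{(\xi,\xi')\in E\times E:(\xi^-,(\xi')^+)\in X\}.
\]
This set has positive measure, because $\nu|_E$ is carried by $X$ and is absolutely continuous with respect to the product of its marginals. Hence $V$ is bounded.
\end{proof}

\section{The upper bound for the bubble diagram}\label{sec:bubble}
The bubble diagram also counts words that the stationary walk sees rarely or never. We now remove the restriction to typical words.

\begin{proposition}\label{prop:bubble}
Under \eqref{eq:MF}, $\sB<\infty$.
\end{proposition}

Enumerate the components, and let $W^{(i)}$ be the thin sets given by Proposition~\ref{prop:typical}. Let $\Omega_j$ consist of the $\omega\in\Omega$ such that, for some $i,t\le j$, every prefix of $T^t\omega$ lies in $W^{(i)}$. The prefixes of elements of $\Omega_j$ form a thin set. Since $P[w]\le K\mu^{-|w|}$,
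\begin{equation}\label{eq:range}
 \gamma_j(x):=P\{\omega\in\Omega_j:\omega\text{ visits }x\}\quad\text{belongs to }\ell^2(\Z^4).
\end{equation}
Let $\Omega_*$ be the set of $\omega$ with $T^t\omega\in\bigcup_j\Omega_j$ for all $t\ge0$, and put $P_*=P|_{\Omega_*}$. For $\omega\in\Omega$, membership in $\Omega_*$ is unchanged by $T$. Thus $P_*$ also satisfies \eqref{eq:conformal}. Ergodicity gives $\xi^+\in\Omega_*$ for $\sM$-almost every $\xi$. Define
\[
 \esc(w)=P_*\{\omega:w\omega\in\Omega\}=\mu^{|w|}P_*[w],\qquad
 W_\delta=\{w\in\cL:\esc(w)\ge\delta\}.
\]
Every suffix of a word in $W_\delta$ lies in $W_\delta$.

\begin{lemma}\label{lem:escape-thin}
For every $\delta>0$, the set $W_\delta$ is thin.
\end{lemma}
\begin{proof}
By \eqref{eq:range}, $P_*\otimes P_*$-almost every pair of walks has finitely many common vertices. Let $F$ be the Green function of the words of $W_\delta$ with length at most $N$. Let $\mathcal R(\omega)$ be the set of endpoints of the prefixes of $\omega$ among these words. Then
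\[
 P_*(x\in\mathcal R)\ge\delta F(x),\qquad
 P_*(x,y\in\mathcal R)\le K\bigl(F(x)F(y-x)+F(y)F(x-y)\bigr).
\]
The second inequality uses closure under suffixes. Thus $J=|\mathcal R(\omega)\cap\mathcal R(\omega')|$ has first moment at least $\delta^2\norm F_2^2$ and second moment at most $4K^2\norm F_2^4$. By the Paley--Zygmund inequality, $J\ge c\norm F_2^2$ on a set of measure at least $c$, with $c>0$ independent of $N$. If $\norm F_2\to\infty$ as $N\to\infty$, a set of pairs of positive measure would have infinitely many common vertices.
\end{proof}

\begin{lemma}\label{lem:most}
There are $\delta>0$ and an integer $M$ such that, for all $t\ge M$,
\[
 \wt\{w\in\cL_{t+M}:w_1\cdots w_t\notin W_\delta\}\le\tfrac14.
\]
\end{lemma}
\begin{proof}
Put $\eps=1/(8K^2)$. By Fubini, $P_*\{\omega:(\xi^-,\omega)\in X\}>0$ for $\sM$-almost every $\xi$. Since $\nu_0\le K^2\sM$, we can choose $\delta>0$ with
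\begin{equation}\label{eq:local-good}
 \nu_0\{\xi_{1-m}\cdots\xi_0\notin W_{3\delta}\}<\eps\qquad\text{for all }m.
\end{equation}
Choose $j$ with $P_*(\Omega\setminus\Omega_j)\le\delta$.

Write $w^{(s)}$ for the suffix of $w$ of length $s$. For $t\ge m$, let $\mathcal B_{t,m}$ be the set of $w\in\cL_t\setminus W_\delta$ with $w^{(m)}\in W_{3\delta}$. For such a word, let $s_*>m$ be the least $s$ with $w^{(s)}\notin W_\delta$. The walks that can follow $w^{(m)}$ but not $w^{(s_*)}$ have $P_*$-measure at least $2\delta$. Each visits one of the points $-S(w^{(s)})$ with $m<s\le s_*$. Hence
\[
 \sum_{m<s\le s_*}\gamma_j\bigl(-S(w^{(s)})\bigr)\ge\delta.
\]
All suffixes in this sum lie in the set $W'$ of self-avoiding words obtained by prefixing one letter to a word of $W_\delta$. Summing over $w$ gives
\[
 \wt(\mathcal B_{t,m})\le\frac K\delta\sum_{v\in W',\ |v|>m}\mu^{-|v|}\gamma_j(-S(v)).
\]
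The set $W'$ is thin by Lemma~\ref{lem:escape-thin}. By \eqref{eq:range}, the right side is the tail of a convergent series. Fix $m$ so that it is at most $\eps$.

By \eqref{eq:local-good} and the definition of $\nu_0$, there is an $M\ge m$ such that
\[
 \wt\{w\in\cL_{2M}:w_{M-m+1}\cdots w_M\notin W_{3\delta}\}\le K\eps.
\]
A word counted in the lemma either ends with one of these words or begins with a word of $\mathcal B_{t,m}$. The total weight is at most $K^2\eps+K\eps\le1/4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bubble}]
Take $\delta,M$ from Lemma~\ref{lem:most} and put $F_n=G_{W_\delta,n}$. For dyadic $n\ge2M$,
\[
 G_n\le(F_{n/2}+F_n)*g_M+e_n,\qquad e_n\ge0,\quad\norm{e_n}_1\le n/4.
\]
Cutting a word at each time in $[n,2n)$ gives
\begin{equation}\label{eq:split}
 G_{4n}\le n^{-1}G_n*(G_{2n}+G_{4n}).
\end{equation}
By Young's convolution inequality,
\[
 \norm{G_{4n}}_2\le6K^2\norm{F_{n/2}+F_n}_2+\tfrac14\bigl(\norm{G_{2n}}_2+\norm{G_{4n}}_2\bigr).
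\]
Thus $\norm{G_{4n}}_2\le8K^2\norm{F_{n/2}+F_n}_2+\frac13\norm{G_{2n}}_2$. Lemma~\ref{lem:escape-thin} gives $\sum^*_n\norm{F_n}_2^2<\infty$, so $\sum^*_n\norm{G_n}_2^2<\infty$. Cauchy--Schwarz in \eqref{eq:split} now gives $\sum^*_nn\norm{G_n}_\infty<\infty$. Apply \eqref{eq:sup-to-l2}.
\end{proof}

\section{A multiscale diffusive estimate}\label{sec:diffusive}
To bound the bubble diagram from below, we need the endpoint of an $n$-step walk to stay in a region of volume $O(n^2)$. Put $Z(w)=e_1\cdot S(w)$ and
\[
 a_n(\theta)=\mu^{-n}\sum_{w\in\cL_n}e^{\theta Z(w)}.
\]

\begin{proposition}\label{prop:diffusive}
Assume \eqref{eq:MF} and $\sB<\infty$. There are $c,C>0$ such that $a_t(\theta)\le C$ whenever $n$ is a power of two, $t\le2n$, and $\theta$ is real with $|\theta|\le cn^{-1/2}$.
\end{proposition}

We assume $\sB<\infty$ throughout this section.

\subsection{Exponential moments}
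For real $\theta$, the sequence $a_n(\theta)$ is submultiplicative. Its growth rate $\Pi(\theta)=\inf_{n\ge1}n^{-1}\log a_n(\theta)$ is even and convex, vanishes at zero, and tends to infinity with $|\theta|$. Define $\theta_n>0$ by $n\Pi(\theta_n)=1$. Convexity gives $\theta_n/2\le\theta_{2n}\le\theta_n$. The following is a tilted form of the bubble inequality of \cite{BFF}; see also \cite[Section 1.5]{MS}.

\begin{lemma}\label{lem:tilt}
We have $a_t(\theta)\le(e\sB)^2e^{t\Pi(\theta)}$. In particular, $a_t(\theta)\le C$ for $t\le2n$ and $|\theta|\le\theta_n$.
\end{lemma}
\begin{proof}
Put $f(z)=\sum_ta_t(\theta)e^{-t\Pi(\theta)}z^t$ for $0<z<1$. Given $u,v\in\cL$, start $v$ at the endpoint of $u$, and cut both at the first vertex of $u$ visited by $v$. This gives $u=u'u''$ and $v=v''v'$ with $u'v'\in\cL$ and $S(u'')+S(v'')=0$. The removed loop carries no tilt, and $\Pi\ge0$. Summing over the loop and the marked word $u'v'$ gives $f^2\le\sB\,(zf)'$. Integrating from $z$ to $1$ yields $f(z)\le\sB/(1-z)$. Apply Lemma~\ref{lem:tauber}.
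\end{proof}

It remains to prove $\theta_n\ge cn^{-1/2}$.

\subsection{Independence of the two ends}
We use a classical consequence of the Rokhlin--Sinai theorem \cite{RS}: for a stationary process with finitely many states, the past and future tail $\sigma$-fields agree up to null sets.

\begin{lemma}\label{lem:tail}
Let $f_k$, $k\in\Z$, be measurable functions on $\Omega$ with $f_{k+1}=f_k\circ T$ $P$-almost everywhere. Then they all equal the same constant $P$-almost everywhere.
\end{lemma}
\begin{proof}
The tail $\sigma$-field of $\sM$ lies in $\cC$, so it is atomic. Choose one of its atoms $D$. Since $\sM$ is finite, $D$ has a finite period $p$ under $T$. Choose $D^\pm\subset\Omega$ with $D=\{\xi^\pm\in D^\pm\}$ up to null sets. For $\omega\in\Omega$ and $j\in\Z/p\Z$, put $\varphi^\pm(\omega)=j$ if, for all large $t$,
\[
 T^t\omega\in D^\pm\quad\Longleftrightarrow\quad t+j\equiv0\pmod p.
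\]
If there is no such $j$, leave $\varphi^\pm(\omega)$ undefined. Then $\varphi^\pm\circ T=\varphi^\pm+1$, the two sides being defined on the same set. For $\sM$-almost every $\xi$,
\begin{equation}\label{eq:classes}
 \varphi^-(\xi^-)=j\quad\Longrightarrow\quad\varphi^+(\xi^+)=-j.
\end{equation}

We show that $\varphi^+$ is defined $P$-almost everywhere and that $p=1$. Let $A=\{\varphi^-=0\}$, which has positive $P$-measure, and let $A'\subset\Omega$ be any set of positive measure. Start a walk $\alpha$ at $0$ and a walk $\omega$ at $y$. The pairs whose ranges come within graph distance $10$ have $P\otimes P$-measure at most $K^2\sum_{|x|_1\le10}(G*G)(y+x)$. This tends to zero as $|y|\to\infty$, because $G\in\ell^2$. For every large $y$, a set of pairs in $A\times A'$ of positive measure therefore has ranges more than $10$ apart.

For such a pair, join closest vertices $S_s(\alpha)$ and $y+S_t(\omega)$ by a geodesic word $b$. Obtain $b'$ from $b$ by replacing its fifth edge with the other three sides of a unit square, in a direction orthogonal to its fourth, fifth, and sixth edges. Both $(T^s\alpha,bT^t\omega)$ and $(T^s\alpha,b'T^t\omega)$ belong to $X$. There are countably many choices of $s,t,b,b'$, so \eqref{eq:conformal} shows that both walks satisfy \eqref{eq:classes} for almost every such pair. Thus $\varphi^+(\omega)$ is defined, and
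\[
 s+t+\varphi^+(\omega)\equiv|b|\equiv|b|+2\pmod p.
\]
As $A'$ was arbitrary, $\varphi^+$ is defined almost everywhere. Moreover $p$ divides $2$. Since $|b|\equiv s+t+|y|_1\pmod2$, the choice $A'=\{\varphi^+=0\}$ with $|y|_1$ odd gives $p=1$.

Each $f_k(\xi^+)$ is tail measurable, hence constant on $D$. The constants agree because $TD=D$. We may choose $D^+$ so that every $f_k$ equals this constant everywhere on $D^+$. For $P$-almost every $\omega$ we have $T^t\omega\in D^+$ for large $t$, and $f_k(\omega)=f_{k-t}(T^t\omega)$.
\end{proof}

\begin{lemma}\label{lem:ends}
Every sequence $n\to\infty$ has a subsequence along which, for a constant $c$ and all $u,v\in\cL$,
\[
 \wt\{w\in\cL_n:uw\in\cL,\ wv\in\cL\}\longrightarrow c\,P\{\omega:u\omega\in\Omega\}\,P\{\omega:\bar v\omega\in\Omega\}.
\]
\end{lemma}
\begin{proof}
By a diagonal argument, the limits
\[
 \Theta_k([u]\times[v])=\lim\wt\{w\in\cL_{n+k}:w\in[u],\ \bar w\in[v]\},\qquad k\in\Z,
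\]
exist along a subsequence and define measures on $\Omega^2$. By \eqref{eq:domination}, they have densities $f_k\le K$ with respect to $P\otimes P$. The words of any fixed length that visit $x$ after time $m$ have weight at most $K\sum_{t>m}g_t(x)$. This tends to zero with $m$, uniformly in the length. Hence the condition of avoiding a fixed finite set, at either end, passes to the limit. In particular, for a letter $a$,
\[
 \Theta_{k+1}([au]\times[v])=\mu^{-1}\Theta_k\bigl(\{\omega\in[u]:a\omega\in\Omega\}\times[v]\bigr).
\]
Comparison with \eqref{eq:conformal} gives $f_{k+1}(\omega,\omega')=f_k(T\omega,\omega')$ almost everywhere. The same holds in the second variable. Lemma~\ref{lem:tail} and Fubini show that $f_0$ is constant, which proves the lemma.
\end{proof}

\subsection{Transfer operators and summation over scales}
We approximate the walk by forbidding intersections only within consecutive pairs of blocks of length $n$. On $\ell^2(\cL_n,\wt)$, let $Q_n(\theta)$ be the operator whose kernel with respect to $\wt$ is
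\[
 \one_{\{uv\in\cL\}}\,e^{\theta(Z(u)+Z(v))/2},\qquad\theta\in\mathbb C.
\]
The cost of passing from $n$ to $2n$ will be an increment of the truncated bubble diagram:
\begin{equation}\label{eq:beta}
 \beta_n=\Bigl\lVert\sum_{t\le2n}g_t\Bigr\rVert_2^2-\Bigl\lVert\sum_{t\le n}g_t\Bigr\rVert_2^2\ge0,\qquad\dsum_n\beta_n\le\sB.
\end{equation}

\begin{lemma}\label{lem:eigenvalue}
There are $c_0,C>0$ such that, for all large dyadic $n$, there is an even analytic function $\Psi_n$ on $|\theta|\le c_0\theta_n$ with $|\Psi_n|\le C$ and $\Psi_n(\theta)\ge n\Pi(\theta)$ for real $\theta$. Moreover,
\begin{equation}\label{eq:doubling}
 |\Psi_{2n}(\theta)-2\Psi_n(\theta)|\le C\beta_n\qquad(|\theta|\le c_0\theta_{2n}).
\end{equation}
\end{lemma}
\begin{proof}
\step{The spectrum at zero tilt}
The kernel of $Q_n(0)^2$ is $\wt\{w\in\cL_n:uw,wv\in\cL\}$, which is at most $K$. Replace $u$ by its last $m$ letters and $v$ by its first $m$ letters. The change in $L^1(\wt\otimes\wt)$ is at most $2K^3\sum_{t>m}\ip{g_t}{G}$, which tends to zero with $m$ uniformly in $n$. Together with Lemma~\ref{lem:ends}, this shows that $Q_n(0)^2$ is within $o(1)$, in Hilbert--Schmidt norm, of an operator $R$ of rank at most one.

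The spectral radius $\lambda_n(0)$ of $Q_n(0)$ is an eigenvalue by Perron--Frobenius. It lies in $[1,K]$, because $\norm{Q_n(0)}\le K$ and $\ip{Q_n(0)^j\one}{\one}\ge\wt(\cL_{(j+1)n})\ge1$. The formula
\[
 (z-R)^{-1}=\frac1z+\frac R{z(z-\tr R)}
\]
now shows that $\tr R=\lambda_n(0)^2+o(1)$, that $\lambda_n(0)$ is algebraically simple, and that all other eigenvalues of $Q_n(0)$ are $o(1)$. Using $(z-Q)^{-1}=(z+Q)(z^2-Q^2)^{-1}$, it also bounds the resolvent of $Q_n(0)$ on the circles $|z|=1/4$ and $|z-\lambda_n(0)|=1/4$, uniformly for large $n$.

\step{Small complex tilts}
For $|\theta|\le\theta_n$, the Hilbert--Schmidt norm of $Q_n(\theta)$ is at most $a_n(\re\theta)\le C$. The Schwarz lemma gives $\norm{Q_n(\theta)-Q_n(0)}\le C|\theta|/\theta_n$. For small $c_0$ and $|\theta|\le c_0\theta_n$, the resolvent bounds on both circles therefore persist. The second circle encloses one simple eigenvalue $\lambda_n(\theta)$, analytic in $\theta$, and the first encloses all the others.

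Put $\Psi_n=\log\lambda_n$, with the principal branch. Negating all letters shows that $\Psi_n$ is even. For real $\theta$, the eigenvalue $\lambda_n(\theta)$ is the spectral radius. It is at least $e^{n\Pi(\theta)}$, since every self-avoiding word satisfies the block constraints.

\step{Comparison of two scales}
Split $u,v\in\cL_{2n}$ into halves $u=u_1u_2$ and $v=v_1v_2$. Obtain $\widetilde Q$ from $Q=Q_{2n}(\theta)$ by relaxing the condition $uv\in\cL$ to $u_2v_1\in\cL$. Then $\tr\widetilde Q^j=\tr Q_n(\theta)^{2j}$ for all $j\ge1$. Hence $\widetilde Q$ and $Q_n(\theta)^2$ have the same nonzero eigenvalues.

The kernel of $\Delta=\widetilde Q-Q$ is supported on the set $\mathcal D$ of pairs with $u_2v_1\in\cL$ and $uv\notin\cL$. For each such pair, a suffix of $u$ of length $s$ and a prefix of $v$ of length $t$ form a closed loop, with $n<\max(s,t)\le2n$. The loop carries no tilt. By Lemma~\ref{lem:tilt},
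\begin{equation}\label{eq:defect}
\begin{split}
 \sum_{(u,v)\in\mathcal D}\mu^{-4n}e^{\re\theta\,(Z(u)+Z(v))}
 &\le\sum_{n<\max(s,t)\le2n}a_{2n-s}(\re\theta)\,a_{2n-t}(\re\theta)\ip{g_s}{g_t}\\
 &\le C\beta_n.
\end{split}
\end{equation}
In particular $\norm\Delta^2\le C\beta_n$.

Let $\mathsf P$ be the spectral projection of $Q$ for $\lambda_{2n}(\theta)$. Its norm is bounded, and $\mathsf P=\lambda_{2n}(\theta)^{-2}Q\mathsf PQ$. Cauchy--Schwarz therefore bounds its kernel by $Ce^{\re\theta\,(Z(u)+Z(v))/2}$. Thus \eqref{eq:defect} also gives $|\tr(\mathsf P\Delta)|\le C\beta_n$.

The eigenvalue of $Q+x\Delta$ inside the circle about $\lambda_{2n}(0)$ is bounded and analytic for $|x|\le c/\norm\Delta$. Its derivative at zero is $\tr(\mathsf P\Delta)$. At $x=1$ it has modulus at least $3/4$, so it equals $\lambda_n(\theta)^2$. Consequently
\[
 |\lambda_n(\theta)^2-\lambda_{2n}(\theta)|\le|\tr(\mathsf P\Delta)|+C\norm\Delta^2\le C\beta_n.
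\]
Taking logarithms proves \eqref{eq:doubling}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:diffusive}]
All indices below are large powers of two. The numbers $\Psi_n(0)$ are nonnegative and bounded, so \eqref{eq:doubling} forces $\Psi_n(0)\to0$. Let $d_n$ be the coefficient of $\theta^2$ in $\Psi_n$. Cauchy's estimates give $|d_{2n}-2d_n|\le C\beta_n\theta_n^{-2}$ and
\begin{equation}\label{eq:taylor}
 n\Pi(\theta)\le\Psi_n(0)+|d_n|\theta^2+C(\theta/\theta_n)^4\qquad(0\le\theta\le c_0\theta_n/2).
\end{equation}
Put $x_n=1/(n\theta_n^2)$ and $y_n=|d_n|/n$. Then
\begin{equation}\label{eq:y}
 y_{2n}\le y_n+C\beta_nx_n.
\end{equation}

Fix a large power of two $L$. If $x_{Ln}\ge x_n$, then $\theta_{Ln}\le L^{-1/2}\theta_n$, and \eqref{eq:taylor} at $\theta_{Ln}$ gives
\[
 \frac1L\le\Psi_n(0)+\frac{y_n}{Lx_{Ln}}+\frac C{L^2}.
\]
It follows that $x_{Ln}\le\max(x_n,2y_n)$ for all $n$ beyond some $n_0$. With $y_n^*=\max_{n_0\le m\le n}y_m$, induction gives $x_n\le C+2y_n^*$. By \eqref{eq:y},
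\[
 1+y_{2n}^*\le(1+C\beta_n)(1+y_n^*).
\]
The product of these factors converges by \eqref{eq:beta}. Thus $y_n^*$ and $x_n$ are bounded, which means $\theta_n\ge cn^{-1/2}$. Lemma~\ref{lem:tilt} finishes the proof.
\end{proof}

\section{Completion of the proof}\label{sec:end}
It remains to convert the diffusive estimate into a lower bound at each scale.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that \eqref{eq:MF} holds. Proposition~\ref{prop:bubble} gives $\sB<\infty$, so Proposition~\ref{prop:diffusive} applies. By lattice symmetry and Markov's inequality, there is a constant $R$ such that
\[
 \wt\{w\in\cL_t:|S(w)|_\infty>R\sqrt n\}\le\tfrac12
\]
for every dyadic $n$ and every $t\le2n$. Since $\wt(\cL_t)\ge1$, the function $G_n$ has mass at least $n/2$ in a box containing at most $Cn^2$ vertices. Cauchy--Schwarz gives $\norm{G_n}_2^2\ge c>0$. Hence
\[
 \sB\ge\dsum_n\norm{G_n}_2^2=\infty,
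\]
a contradiction. This proves the first assertion in \eqref{eq:main}.

The second follows from Lemma~\ref{lem:tauber} applied to $x_n=c_n\mu^{-n}$. If the third failed, there would be a $\delta>0$ with $c_{2n}\ge\delta c_n^2$ for all $n\ge1$. Iteration would give $\delta c_{2^jn}\ge(\delta c_n)^{2^j}$. Taking roots and letting $j\to\infty$ would yield $\delta c_n\le\mu^n$, contrary to the first assertion.
\end{proof}

\end{document}
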